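\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\dirac}{\boldsymbol{\delta}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}:}

\title{\bf Indirect-direct simplification beyond blow-up in a chemotaxis system with indirect signalling}
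\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the limit $(\eps,\tau)\to(0,0)$ of
\[
\partial_t n=\Delta n-\nabla\cdot(n\nabla c),\qquad
\eps\partial_t c=\Delta c-c+w,\qquad
\eps\partial_t w=\tau\Delta w-w+n
\]
on a flat two-dimensional torus, or a rectangle with no-flux conditions, for data of any mass and for all times. The formal limit is the Keller--Segel system, which may blow up. We prove that if $\eps/\tau\to\lambda\in[0,\infty)$, then the whole family $n$ converges to the sum of a density and finitely many Dirac masses. Except at finitely many times, the limit is a classical solution of a point dynamics in which an aggregate of mass $m\ge8\pi$ absorbs the surrounding cells and moves with mobility
\[
\frac{8\pi}{8\pi+\lambda(m-8\pi)}.
\]
This point dynamics has a unique solution through all collapses and collisions. For suitable data, different values of $\lambda$ give different limits, so after blow-up the simplification depends on how $(\eps,\tau)$ approaches the origin.
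\end{abstract}

\tableofcontents

\section{Introduction}

In many aggregation processes the moving population does not release its attractant itself. It produces an intermediate substance, from which the attractant is made. A basic model of this mechanism, analysed by Fujie and Senba \cite{FS}, is
\begin{equation}\label{sys}
\left\{\begin{aligned}
\partial_t n&=\Delta n-\nabla\cdot(n\nabla c),\\
\eps\partial_t c&=\Delta c-c+w,\\
\eps\partial_t w&=\tau\Delta w-w+n
\end{aligned}\right.
\quad\text{in }\Omega\times(0,\infty),\qquad (n,c,w)|_{t=0}=(n_0,c_0,w_0).
\end{equation}
Here $n$ is the cell density, $w$ the intermediate and $c$ the attractant. Setting $\eps=\tau=0$ gives $w=n$ and the Keller--Segel system
\begin{equation}\label{KS}
\partial_t n=\Delta n-\nabla\cdot(n\nabla c),\qquad \Delta c-c+n=0 .
\end{equation}
Following Bui, Huynh, Tang and Tran \cite{BHTT}, we call the passage from \eqref{sys} to \eqref{KS} the \emph{indirect-direct simplification} (IDS).

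In two dimensions the solutions of \eqref{sys} are global, whereas those of \eqref{KS} can collapse to Dirac masses in finite time. System \eqref{sys} therefore has to do something after its formal limit has broken down. This paper determines what it does when $\eps/\tau$ stays bounded. We work on a flat torus $\Omega=\mathbb R^2/(L_1\mathbb Z\times L_2\mathbb Z)$.

\subsection{State of the art}

In smooth bounded planar domains, the IDS was justified for mass below $4\pi$ by Li and Xiang \cite{LX} when $\tau=0$, and in \cite{BHTT} for $(\eps,\tau)\to(0,0)$, with convergence rates. A related limit for a phenotype-switching model is treated in \cite{PW,LS}. The mass condition in \cite{LX,BHTT} keeps the limit smooth, and these results do not concern times after a collapse. For fixed parameters, \eqref{sys} itself blows up only in higher dimensions; see \cite{MLL} for the critical dimension four.

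The continuation of the Keller--Segel system after blow-up has been studied through other regularisations. For a saturated chemotactic flux, Vel\'azquez \cite{V1} derived by matched asymptotics a \emph{point dynamics}, in which Dirac masses grow and move with a mass-dependent mobility. He proved its local solvability for regular data in \cite{V2}. Dolbeault and Schmeiser \cite{DS}, building on Poupaud \cite{P}, mollified the interaction kernel and obtained subsequential limits that solve an equation with a defect measure. They derived a point dynamics with mobility one under the assumption that the limit consists of a smooth part and smoothly moving atoms. Luckhaus, Sugiyama and Vel\'azquez \cite{LSV} constructed subsequential limits with finitely many atoms for two further regularisations, and showed that the limits differ. Bedrossian and Masmoudi \cite{BM} proved local uniqueness for measure data whose atoms are smaller than $8\pi$, which excludes the atoms created by a collapse.

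For \eqref{sys} we prove both the structure of the limit and the law of motion, without assumptions on the limit, and we prove uniqueness through the singular times.

\subsection{Main results, challenges and key ideas}

{\bf Notations}: $B_R(X)$ is an open ball, $|z|$ is the distance from $z$ to $0$, and $r_*\le1$ is fixed so that balls of radius $8r_*$ are Euclidean. For a measure or density $\mu$ we write $\mu(A)$ for the mass of $A$ and $\la\mu,\varphi\ra=\int\varphi\,d\mu$. We fix a smooth radial cut-off $0\le\zeta\le1$, equal to $1$ on $B_1$ and supported in $B_2$, and put
\[
\zeta_{R,X}=\zeta\Big(\frac{\cdot-X}{R}\Big),\qquad
\cT_\mu(X,R)=\int_{|x-X|\ge R}\frac{R}{|x-X|}\,d\mu,\qquad
a(m)=\frac{m(m-8\pi)}{8\pi}.
\]
The Green function of $1-\Delta$ is $G$. On $B_{4r_*}$, the field $\nabla G(z)+z/(2\pi|z|^2)$ is odd and log-Lipschitz. Constants $C$ may depend on $\Omega$, the data, a time horizon $T$, an upper bound for $\eps/\tau$ and fixed test functions, but not otherwise on $\kappa=(\eps,\tau)$.

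\begin{assumption}\label{ass}
The data $(n_0,c_0,w_0)\in C^1(\Omega)\times C^2(\Omega)^2$ are nonnegative, and $M:=\int_\Omega n_0>0$.
\end{assumption}

\begin{definition}\label{def}
Let $\lambda\ge0$. A \emph{$\lambda$-continuation} of $n_0$ is a weakly continuous family $(\mu(t))_{t\ge0}$ of nonnegative measures with $\mu(0)=n_0$ and the following property. There are finitely many times $0=T_0<\dots<T_K<T_{K+1}=\infty$ such that on each $[T_k,T_{k+1})$
\[
\mu(t)=\rho(t)\,dx+\sum_{i=1}^{J_k}m_i(t)\dirac_{x_i(t)},\qquad m_i(t)\ge8\pi,\quad x_i(t)\text{ distinct},
\]
where:
\begin{itemize}
\item[(i)] $x_i$ and $m_i$ are continuous on $[T_k,T_{k+1})$ and $C^1$ on $(T_k,T_{k+1})$;
\item[(ii)] $\rho$ is continuous on $\Omega\times[T_k,T_{k+1})$, except possibly at the points $(x_i(T_k),T_k)$, and is $C^{2,1}$ off the curves $x_i$ for $t>T_k$;
\item[(iii)] with $c=G*\mu$ and $c_i=c-m_iG(\cdot-x_i)$, for $t>T_k$,
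\begin{equation}\label{PD}
\left\{\begin{aligned}
\partial_t\rho&=\Delta\rho-\nabla\cdot(\rho\nabla c)\quad\text{off the curves},\\
\dot m_i&=m_i\,\rho(x_i,t),\\
\dot x_i&=\frac{8\pi}{8\pi+\lambda(m_i-8\pi)}\,\nabla c_i(x_i,t).
\end{aligned}\right.
\end{equation}
\end{itemize}
\end{definition}

\begin{theorem}[IDS beyond blow-up]\label{main}
Let Assumption \ref{ass} hold and let $\lambda\in[0,\infty)$.

\smallskip\noindent a) There is exactly one $\lambda$-continuation $\mu^\lambda$ of $n_0$.

\smallskip\noindent b) Let $(n_\kappa,c_\kappa,w_\kappa)$ solve \eqref{sys}. As $\kappa\to(0,0)$ with $\eps/\tau\to\lambda$,
\[
\begin{array}{ll}
n_\kappa(t)\rightharpoonup\mu^\lambda(t)&\text{as measures, locally uniformly in }t\ge0,\\
n_\kappa\to\rho&\text{locally uniformly in }\Omega\times[0,\infty)\text{ away from the atoms},\\
w_\kappa(t)\rightharpoonup\mu^\lambda(t)&\text{as measures, for every }t>0,\\
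c_\kappa(t)\to G*\mu^\lambda(t)&\text{in }W^{1,p}(\Omega),\text{ for every }t>0\text{ and }1\le p<2.
\end{array}
\]
\end{theorem}

\begin{corollary}[The limit depends on the path]\label{cor}
There are smooth data for which the continuations $\mu^\lambda$, $\lambda\ge0$, are pairwise different. For these data, along a sequence $\kappa\to(0,0)$ with $\eps/\tau$ bounded, $n_\kappa$ converges in $\mathcal D'(\Omega\times(0,\infty))$ if and only if $\eps/\tau$ converges.
\end{corollary}

\begin{remark}\hfill
\begin{itemize}
\item Until the first atom appears, every $\mu^\lambda$ is the classical solution of \eqref{KS}. The ratio $\eps/\tau$ becomes visible only after blow-up.
\item For $\lambda=0$ the mobility is one, as in \cite{DS}. In the fast reaction scaling $\eps=\tau$ it is $8\pi/m$.
\item A solution in a rectangle with no-flux conditions and compatible data extends to a torus by even reflection. The theorem thus covers rectangles, including aggregates on edges and in corners. There $m_i$ is twice, respectively four times, the mass inside the rectangle.
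\item Curved boundaries, the regime $\eps/\tau\to\infty$ and convergence rates are not treated.
\end{itemize}
\end{remark}

The first challenge is the delay in signal production. An aggregate has width $\sqrt\tau$, and when it moves its signal lags behind. The resulting force does not vanish in the limit. The Lyapunov functional bounds it only by $|\log\tau|^{1/2}$, because the dissipated energy diverges. We show that this force is a pure friction with coefficient $\lambda a(m)$. The coefficient comes from a virial identity. To exclude propulsion by changes of shape, we prove a quantitative symmetry estimate based on the continuous Steiner symmetrisation argument of \cite{CHVY}.

The second challenge is compactness in time, since the usual symmetrisation of the drift \cite{SS} does not control the friction. We add to $n$ a multiple of the energy density divided by $|\log\tau|$, in the spirit of Ginzburg--Landau vortex dynamics \cite{JS}. The sum obeys a balance law without the friction term. We then show that atoms never evaporate or split, using a test function from the blow-up criteria of \cite{BCKZ} with a moving centre.

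The third challenge is uniqueness, because at a singular time the density is only known to be integrable. As in \cite{GG,BM}, we use norms that are invariant under scaling. We close the estimate by duality, using solutions of an adjoint problem that vanish at the atoms.

\medskip
{\bf Organisation}: Section \ref{s2} contains the uniform estimates and Section \ref{s3} computes the friction. We pass to the limit in Section \ref{s4}. Section \ref{s5} derives \eqref{PD} and proves uniqueness. Auxiliary results are in Appendix \ref{app}.

\section{Uniform estimates}\label{s2}

In Sections \ref{s2}--\ref{s4} we fix a sequence $\kappa\to(0,0)$ with $\lambda_\kappa:=\eps/\tau\to\lambda$, drop the index $\kappa$ from the solution, and put
\[
\delta=\sqrt\tau,\qquad \ell=\log(1/\delta).
\]
Thus $\eps\le C\delta^2$. We always assume that $\kappa$ is small.

\subsection{The delayed signal and the Lyapunov functional}

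Let $P_r$ be the heat kernel of $\Omega$, and define
\[
\mathcal K_s=\frac1{1-\tau}\int_{\tau s}^sP_r\,dr,\qquad
\mathcal L_s=\int_s^\infty e^{-r}\mathcal K_r\,dr,\qquad
G_\tau=\mathcal L_0,\qquad H=\int_0^\infty\mathcal L_s\,ds,
\]
\[
\Lambda(z)=\int_0^\infty e^{-s-|z|^2/(4\tau s)}\,ds,\qquad
\nabla K(z)=-\frac{z}{2\pi|z|^2}\big(1-\Lambda(z)\big).
\]
The properties of these kernels are collected in Lemma \ref{kernels}, which we use freely. Since $G_\tau$ is the Green function of $(1-\Delta)(1-\tau\Delta)$, the function $\bar c=G_\tau*n$ is the signal without delay. Set
\[
j=n\nabla c-\nabla n,\qquad \bar j=n\nabla\bar c-\nabla n,\qquad
E(t)=1+\int_\Omega\frac{|j|^2+|\bar j|^2}{n}.
\]
Extend $n=n_0$ and $j=0$ to $t<0$, so that $\partial_tn=-\nabla\cdot j$ for all $t$. Two applications of Duhamel's formula give
\begin{equation}\label{rep}
c(t)=\int_0^\infty e^{-s}\mathcal K_s*n(t-\eps s)\,ds+c^{\rm in}(t),\qquad
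\|c^{\rm in}(t)\|_{C^1}\le Ce^{-t/(2\eps)},
\end{equation}
and therefore
\begin{equation}\label{delay}
\nabla(c-\bar c)(t)=\eps\int_0^\infty\nabla^2\mathcal L_s*j(t-\eps s)\,ds+\nabla c^{\rm in}(t).
\end{equation}

\begin{lemma}\label{basic}
The classical solution of \eqref{sys} is global, and
\[
\|c\|_\infty\le C\ell,\qquad\|\nabla c\|_\infty\le C\delta^{-1},\qquad
\|n\|_\infty\le C\delta^{-2},\qquad\int_0^TE\le C\ell .
\]
\end{lemma}

\begin{proof}
The first two bounds follow from \eqref{rep} and conservation of mass. The third follows from \eqref{L1} on cylinders of radius $\delta$, and it implies global existence. The Lyapunov functional of \cite{FS} and \cite[Lemma 2.2]{BHTT},
\[
\mathcal E=\int_\Omega\Big(n(\log n-c)+\frac{\eps^2}2|\partial_tc|^2+\frac\tau2|\Delta c|^2+\frac{1+\tau}2|\nabla c|^2+\frac12c^2\Big),
\]
satisfies $\mathcal E'\le-\int|j|^2/n$; the integrations by parts are the same on the torus. As $\mathcal E(0)\le C$ and $\mathcal E\ge-C-M\|c\|_\infty$, we get $\int_0^\infty\!\int|j|^2/n\le C\ell$. By \eqref{delay},
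\[
\|\nabla(c-\bar c)(t)\|_\infty\le C\int_0^\infty\omega(s)\|j(t-\eps s)\|_1\,ds+Ce^{-t/(2\eps)},\qquad\omega(s):=e^{-s}(1+s^{-1/2}).
\]
The square of this has time integral at most $C\ell$, which gives the bound for $\bar j$.
\end{proof}

We call a time \emph{good} if $E(t)\le\ell^4$. The other times in $[0,T]$ have measure at most $C\ell^{-3}$. For functions of time we write
\[
A\simeq B\quad\text{if}\quad\sup_{t\le T}\Big|\int_0^t(A-B)\Big|\to0 .
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{negl}
A\simeq0\quad\text{if }|A|\le C\sqrt E\text{ at all times and }|A|\le C\ell^{-3/4}\sqrt E\text{ at good times.}
\end{equation}
The continuity equation gives
\begin{equation}\label{lip}
|\la n(t)-n(s),\psi\ra|\le C\Lip(\psi)\int_s^t\sqrt E .
\end{equation}

\subsection{Local boundedness where the mass is small}

\begin{lemma}\label{epsreg}
There is $\eta_1>0$ with the following property. Let $R\le r_*$, and suppose that $n(t)(B_R(x_0))\le\eta\le\eta_1$ for $t_0-R^2\le t\le t_0$. Then $n\le CR^{-2}$ and $|\nabla c|\le CR^{-1}$ on the parabolic cylinder of radius $R/4$ with top centre $(x_0,t_0)$. If $t_0\ge R^2$, then also $n(x_0,t_0)\le C\eta R^{-2}$.
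\end{lemma}

\begin{proof}
Suppose that $n\le AL^{-2}$ on a cylinder of radius $L\le1$. Then $|\nabla c|\le C_A/L$ on the cylinder of half the radius. Indeed, in \eqref{rep} the range $\eps s\le L^2/2$ contributes at most $C_A/L$, and the rest at most
\[
C\int_{L^2/(2\eps)}^\infty e^{-s}(\delta\sqrt s)^{-1}\,ds\le C/L .
\]
Now let $d=R-\max\{|x-x_0|,\sqrt{t_0-t}\}$. Let $(x_1,t_1)$ maximise $d^2n$ on the cylinder $\{d\ge0\}$, and put $L=n(x_1,t_1)^{-1/2}$. If $t_1\le0$ or $d(x_1,t_1)\le2L$, then $d^2n\le C$. Otherwise $n\le4L^{-2}$ on the cylinder of radius $L$ at $(x_1,t_1)$. The first observation and \eqref{L1} then give $L^{-2}\le C\eta_1L^{-2}+C$, so again $d^2n\le C$ if $\eta_1$ is small. The remaining claims follow from the first observation and \eqref{L1}.
\end{proof}

\section{The friction on an aggregate}\label{s3}

We use the radii $r_0=\ell^{-10}$, $r_1=\ell^{-6}$, $r_2=\delta^{2/3}$, and the functions
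\[
f=\frac{\bar c/2-\log n}{2\ell},\qquad
F(x)=\Big(\frac{\la n,\zeta_{r_2,x}\ra}{8\pi}-1\Big)_+,\qquad
\mathbb M=\eps\nabla^2H*n,\qquad
D(x)=\int\frac{\delta^2n(y)\,dy}{(|x-y|+\delta)^2}.
\]
The product $nf$ is a rescaled energy density. We have $|\mathbb M|+\Lambda*n\le CD\le C$. By Lemma \ref{basic}, for every set $Z$ and at every time,
\begin{equation}\label{fZ}
\int_Znf^2\le C\big(n(Z)+\ell^{-2}\big).
\end{equation}

\subsection{The density at good times}

In this subsection a good time is fixed, so $\|\bar j\|_1\le C\ell^2$.

\begin{lemma}\label{small}
There is $\eta_2\in(0,1)$ such that, if $s\le r_0$ and $n(B_s(X))\le\eta_2$, then
\[
\|n\|_{L^2(B_{s/2}(X))}\le C/s,\qquad D(X)\le C\delta/s .
\]
\end{lemma}

\begin{proof}
Let $\phi=\zeta_{s/2,X}$. We use $\nabla n=n\nabla\bar c-\bar j$, the bound $\phi(x)\le\phi(y)+C|x-y|/s$, and the Sobolev and Hardy--Littlewood--Sobolev inequalities:
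\[
\|\phi^2n\|_2\le C\|\phi^2n\|_{W^{1,1}}\le\frac Cs+C\iint\frac{(\phi n)(x)(\phi n)(y)}{|x-y|}\le\frac Cs+C\|\phi n\|_{4/3}^2\le\frac Cs+C\eta_2\|\phi^2n\|_2 .
\]
This gives the first bound. For the second, split the integral at $|X-y|=s/2$ and use the Cauchy--Schwarz inequality on the inner part.
\end{proof}

\begin{lemma}\label{tail}
Let $s\le r_0$ and $n(B_s(X))\ge\eta_2/2$. For $s\le R\le r_*/2$, with $B_R=B_R(X)$ and $\cT(R)=\cT_n(X,R)$,
\begin{align}
\frac1{4\pi}\iint_{B_R\times B_R}\Lambda(x-y)n(x)n(y)&=2a\big(n(B_R)\big)+O\big(\cT(R)+\ell^2R\big),\label{poh}\\
\cT(R)&\le C\big((s/R)^{3/2}+\ell^2R\big).\label{T}
\end{align}
In particular, $n(B_{R'}\setminus B_R)\le C\big((s/R)^{3/2}+\ell^2R'\big)$ for $s\le R\le R'\le r_*/2$.
\end{lemma}

\begin{proof}
Let $X=0$. Let $\psi$ be Lipschitz, nondecreasing and constant on $[r_*/2,\infty)$, with $\psi(0)=0$. The field $\xi=\psi(|x|)x/|x|$ is the gradient of a convex function, so
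\[
\Xi(x,y):=\frac{(\xi(x)-\xi(y))\cdot(x-y)}{|x-y|^2}\ge0 .
\]
Multiplying $\bar j$ by $\zeta_{r_*,0}\,\xi$, integrating and symmetrising gives
\begin{equation}\label{vir}
\int_{B_{r_*}}\Big(\psi'+\frac{\psi}{|x|}\Big)n-\frac1{4\pi}\iint_{B_{r_*}\times B_{r_*}}\Xi\,(1-\Lambda(x-y))\,n(x)n(y)=O(\ell^2\sup\psi).
\end{equation}
For $\psi=\min\{\cdot,R\}$ we have $\Xi=1$ on $B_R\times B_R$, and $\Xi\le CR/\max\{|x|,|y|\}$ elsewhere. This proves \eqref{poh}.

Since $\sum_{k\ge0}\cT(2^ks)\le2M$, for any $\eta>0$ there is $R_1\in[s,C_\eta s]$ with $\cT(R_1)\le\eta$. The left side of \eqref{poh} is nonnegative and $n(B_{R_1})\ge\eta_2/2$. Hence, for a small fixed $\eta$, we have $n(B_{R_1})\ge7.5\pi$.

Now take $\psi=\min\{\cdot,R\}^{5/2}$ with $R\ge AR_1$, where $A$ is a large constant; for smaller $R$, \eqref{T} is trivial. Note that $s\ge\delta/C$ by Lemma \ref{basic}. For $|y|\le R_1$ and $|x|\ge AR_1$ we therefore have
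\[
\Xi\,(1-\Lambda)\ge(1-C/A)\,\psi(|x|)/|x| .
\]
Keeping only these pairs, in both orders, bounds the second term of \eqref{vir} from below by $3.7\int_{AR_1\le|x|<r_*}n\psi/|x|$. As $\psi'+\psi/|x|\le3.5\,\psi/|x|$, we obtain
\[
\int_{AR_1\le|x|<r_*}\frac{\psi}{|x|}\,n\le C\big(s^{3/2}+\ell^2R^{5/2}\big).
\]
Dividing by $R^{3/2}$ gives \eqref{T}. The last claim follows by summing over dyadic annuli.
\end{proof}

\begin{lemma}\label{cores}
There are at most $C$ points $X_i$, called \emph{cores}, at mutual distances at least $\ell^{-3}/2$, and numbers $m_i$, such that $n(B_{\ell^3\delta}(X_i))\ge\eta_2$ and
\begin{gather}
n(B_R(X_i))=m_i+O(\ell^{-3})\ \text{ for }r_2/4\le R\le4r_2,\qquad
F=\frac{a(m_i)}{m_i}+O(\ell^{-3})\ \text{ on }B_{r_2/2}(X_i),\label{c1}\\
|\mathbb M|+F\le C\ell^{-3}\ \text{ outside }\textstyle\bigcup_iB_{3r_2}(X_i).\label{c2}
\end{gather}
Moreover, for each $\varphi\in C(\Omega)$ and uniformly over good times,
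\begin{equation}\label{c3}
\int n|f-F|^2\le C\ell^{-2}\log^2\ell,\qquad
\frac1{4\pi}\int\varphi\,n\,\Lambda*n=2\int\varphi\,nF+o(1).
\end{equation}
\end{lemma}

\begin{proof}
\step{Selection} Let $\mathcal X=\{x:n(B_{r_0}(x))\ge\eta_2\}$. By Lemma \ref{tail}, two points of $\mathcal X$ are either within $Cr_0$ of each other or at least $\ell^{-3}/2$ apart. So $\mathcal X$ splits into at most $M/\eta_2$ compact classes. In each class choose $X_i$ and the smallest possible $s_i\le r_0$ with $n(B_{s_i}(X_i))\ge\eta_2$. Put
\[
B_i=B_{r_1}(X_i),\qquad B_i'=B_{\ell^2s_i}(X_i),\qquad m_i=n(B_i').
\]
Lemma \ref{tail} gives $n(B_{3r_1}(X_i))\le m_i+C\ell^{-3}$. By minimality, Lemma \ref{small} applies with $s=s_i$ at every point of $B_i$. It applies with $s=r_0$ at every point outside $\bigcup B_i$. By \eqref{poh},
\begin{equation}\label{pohi}
2a(m_i)+O(\ell^{-3})=\frac1{4\pi}\iint_{B_i'\times B_i'}\Lambda\,n\,n\in[0,C\delta/s_i].
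\end{equation}
Hence
\begin{equation}\label{mi}
-C\ell^{-3}\le m_i-8\pi\le C(\delta/s_i+\ell^{-3}).
\end{equation}

The cores are those $X_i$ with $s_i\le\ell^3\delta$. For them \eqref{c1} is now clear. At $x\in B_i\setminus B_{3r_2}(X_i)$ we have $n(B_{2r_2}(x))\le C\ell^{-3}$, so $F(x)=0$ and $D(x)\le C\delta/r_2$. For the other classes, $|m_i-8\pi|\le C\ell^{-3}$, and $F+D\le C\ell^{-3}$ on $B_i$. Outside $\bigcup B_i$ we have $F=0$ and $D\le C\delta/r_0$. This proves \eqref{c2}. It also shows that $F=a(m_i)/m_i+O(\ell^{-3})$ on $B_i'$ for every class. Together with \eqref{pohi}, this gives the second part of \eqref{c3}.

\step{The function $f$} Covering $B_i'$ by balls of radius $s_i/2$ gives $\|n\|_{L^2(B_i')}\le C\ell^2/s_i$. Therefore $\ell^{-6}\le ns_i^2\le\ell^6$ on $B_i'$, except on a set of $n$-mass at most $C\ell^{-2}$. The logarithmic expansion of $G_\tau$, the local $L^2$ bound and $n(B_i\setminus B_i')\le C\ell^{-3}$ give
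\[
\bar c=\frac{m_i}{2\pi}\log\frac1{s_i}+O(\log\ell)\quad\text{on }B_i'.
\]
By \eqref{mi}, $|m_i-8\pi|\,|\log(s_i/\delta)|\le C$. Off the exceptional set we thus have, on $B_i'$,
\[
2\ell f=\Big(\frac{m_i}{4\pi}-2\Big)\log\frac1{s_i}+O(\log\ell)=2\ell F+O(\log\ell).
\]
Outside $\bigcup B_i$ the $L^2$ norm of $n$ is at most $C\ell^{20}$, and $0\le\bar c\le C\log\ell$. So $2\ell f=O(\log\ell)$ there, again except on a set of mass $C\ell^{-2}$. We apply \eqref{fZ} to the exceptional sets and to the sets $B_i\setminus B_i'$, and obtain the first part of \eqref{c3}.
\end{proof}

\begin{lemma}\label{sym}
Suppose that $n(B_{2\ell^3\delta}(X))\ge\eta_2/2$, and let $N=\zeta_{r_2,X}\,n$. Let $\mathcal R$ be the reflection in any line through the centre of mass of $N$. Then, for all Lipschitz functions $\psi$,
\[
|\la N,\psi-\psi\circ\mathcal R\ra|\le C\ell^5\delta^{7/6}\Lip(\psi).
\]
\end{lemma}

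\begin{proof}
Let $X=0$, $\phi=\zeta_{r_2,0}$ and $g=\nabla N-N\,\nabla K*N$. Then
\[
g=n\nabla\phi-\phi\bar j+N(\nabla G_\tau*n-\nabla K*N).
\]
By \eqref{T}, $\cT:=\cT_n(0,r_2/4)\le C\ell^5\delta^{1/2}$. Moreover,
\[
\|g\|_1\le\frac{C\cT}{r_2}+C\ell^2+C\iint\frac{N(x)(1-\phi(y))n(y)}{|x-y|}.
\]
Pairs with $|x-y|\ge|y|/4$ contribute at most $C\cT/r_2$. In the other pairs, both points lie in the annulus $A=\{r_2/2\le|x|\le3r_2\}$. They contribute at most $Cn(A)\|n\|_{L^2(A)}\le C\cT/r_2$, by Lemma \ref{small}. Finally, $(1-\Lambda(z))/|z|^2$ decreases in $|z|$, so it is at least $1/(Cr_2^2)$ for $|z|\le4r_2$. Lemma \ref{steiner} gives the bound $Cr_2^2\|g\|_1\Lip(\psi)$, as claimed.
\end{proof}

\subsection{Computation of the delay force}

\begin{proposition}\label{drag}
For every smooth vector field $\xi$ on $\Omega$,
\[
\int n\,\xi\cdot\nabla(c-\bar c)\simeq-\lambda_\kappa\int F\,\xi\cdot j .
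\]
\end{proposition}

\begin{proof}
\step{Removing the time shift} The term $c^{\rm in}$ in \eqref{delay} is negligible. Put $U_s=\eps\nabla^2\mathcal L_s*(n\xi)$. The rest of the left side equals $\int_0^\infty\!\int U_s(t)\cdot j(t-\eps s)\,dx\,ds$. By \eqref{lip},
\[
|U_s|\le C\omega(s),\qquad |U_s(t+\eps s)-U_s(t)|\le C\omega(s)\,\delta^{-1}\int_t^{t+\eps s}\sqrt E .
\]
After integration in time, we may therefore replace $j(t-\eps s)$ by $j(t)$. The error is at most
\[
C\int_0^\infty\omega(s)\big(\delta^{-1}\eps s\ell+\sqrt{\eps s\ell}\,\big)\,ds\to0 .
\]
Next, $\int_0^\infty U_s\,ds=\mathbb M\xi+O(\delta)$. It remains to show that $\int\xi\cdot(\mathbb M+\lambda_\kappa F)j\simeq0$.

\step{Freezing the coefficients} Let $\sigma=\delta^{9/8}$. By averaging over shifts, choose a time grid of step $\sigma$ on which $\sigma\sum E\le C\ell$. Call a grid interval $I=[t_1,t_2]$ good if $t_1$ and $t_2$ are good and $\int_IE\le\sigma\ell^4$. The other intervals have total length at most $C\ell^{-3}$. They are negligible, and so are incomplete intervals at the ends. It suffices to prove, for good $I$,
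\begin{equation}\label{goal}
\Big|\int_I\!\int\xi\cdot(\mathbb M+\lambda_\kappa F)j\Big|\le C\ell^{-1}\int_I\sqrt E .
\end{equation}
On $I$, the right side of \eqref{lip} is at most $C\sigma\ell^2\Lip(\psi)$. Hence $\mathbb M+\lambda_\kappa F$ differs from its value $\mathbb A$ at $t_1$ by $O(\sigma\ell^2/\delta)$. Let $X_i$ be the cores at $t_1$. By \eqref{c2}, the region outside the balls $B_{3r_2}(X_i)$ satisfies the bound in \eqref{goal}. By \eqref{c1} and \eqref{lip}, the annuli $B_{3r_2}(X_i)\setminus B_{r_2/2}(X_i)$ have mass at most $C\ell^{-3}$ throughout $I$. So the integral of $|j|$ over them is at most $C\ell^{-3/2}\sqrt E$.

\step{A single core} Let $\phi=\zeta_{r_2,X_i}$, $N=\phi\,n(t_1)$ and $N'=\phi\,n(t_2)$, with centres of mass $Y$ and $Y'$. By \eqref{lip}, $|Y'-Y|\le C\sigma\ell^2$, and Lemma \ref{sym} applies to both $N$ and $N'$. The point reflection in the centre of mass is a product of two line reflections, so it obeys the same estimate. Write $\beta=\ell^5\delta^{7/6}$. Let $N^e$ be the even part of $N$ about $Y$, and put
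\[
\Psi=\eps\nabla H*N^e+\lambda_\kappa\frac{a(m_i)}{m_i}(x-Y).
\]
This field is odd about $Y$. It satisfies $|\nabla\Psi|+|\nabla(\phi\Psi)|\le C$ and $|\nabla^2\Psi|\le C/\delta$. On $B_{r_2/2}(X_i)$ we have $\nabla\Psi=\mathbb A+O(\ell^{-3})$. Up to errors allowed in \eqref{goal}, the contribution of this core is therefore the scalar product of $\xi(X_i)$ with
\[
\int_I\!\int\nabla(\phi\Psi)\,j=\la N',\Psi\ra-\la N,\Psi\ra .
\]
Oddness gives $\la N,\Psi\ra=O(\beta)$. Reflecting in $Y'$ and using oddness about $Y$, we get
\begin{align*}
\la N',\Psi\ra&=\tfrac12\big\la N',\Psi-\Psi(\cdot-2(Y'-Y))\big\ra+O(\beta)\\
&=\la N,\nabla\Psi\ra(Y'-Y)+O(\beta+\sigma^2\ell^4/\delta).
\end{align*}
It remains to compute $\la N,\nabla\Psi\ra$. Consider the symmetric matrix $\mathbb T=\eps\iint\nabla^2H(x-y)N(x)N(y)$. By Lemmas \ref{sym} and \ref{kernels}(c), conjugation with any reflection changes it by $O(\beta/\delta)$. So it is a multiple of the identity up to this error. By Lemma \ref{kernels}(c) and \eqref{poh},
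\[
\tr\mathbb T=-\frac{\lambda_\kappa}{4\pi}\iint\Lambda\,N\,N+O(\eps\ell)=-2\lambda_\kappa a(m_i)+O(\ell^{-3}).
\]
Thus $\la N,\nabla\Psi\ra=\mathbb T+\lambda_\kappa a(m_i)\,{\rm Id}+O(\ell^{-3})=O(\ell^{-3})$. Since $\beta\le\sigma/\ell$, the contribution of the core is $O(\sigma/\ell)$. As $E\ge1$, this proves \eqref{goal}.
\end{proof}

\subsection{Balance laws for mass and energy}

Put $\theta_\kappa=j\cdot\bar j/(2\ell n)$, which is bounded in $L^1(\Omega\times(0,T))$, and
\[
Q_\kappa[\varphi]=\int\bar j\cdot\nabla\varphi=\int n\Delta\varphi+\frac12\iint(\nabla\varphi(x)-\nabla\varphi(y))\cdot\nabla G_\tau(x-y)\,n(x)n(y).
\]
The symmetrised form shows that
\begin{equation}\label{Qb}
|Q_\kappa[\varphi]|\le C\|\nabla^2\varphi\|_\infty\,n(\supp\nabla\varphi).
\end{equation}

\begin{proposition}\label{balance}
For $\varphi\in C^\infty(\Omega)$,
\begin{equation}\label{bal}
\frac d{dt}\la n,\varphi\ra\simeq Q_\kappa[\varphi]-\lambda_\kappa\int Fj\cdot\nabla\varphi,\qquad
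\frac d{dt}\la nf,\varphi\ra\simeq\int Fj\cdot\nabla\varphi+\la\theta_\kappa,\varphi\ra .
\end{equation}
Every weak limit of $\theta_\kappa$ is nonnegative on $\Omega\times(0,T)$.
\end{proposition}

\begin{proof}
The first relation is Proposition \ref{drag}. For the second, we have $-2\ell nf=n\log n-n\bar c/2$, and
\begin{align*}
\frac d{dt}\int\varphi\Big(n\log n-\frac{n\bar c}2\Big)={}&\int j\cdot\nabla\varphi\,\Big(\log n+1-\frac{\bar c}2\Big)-\int\varphi\,\frac{j\cdot\bar j}n\\
&+\frac12\int j\cdot\big(\varphi\nabla\bar c-\nabla G_\tau*(\varphi n)\big).
\end{align*}
The last bracket is bounded. We divide by $-2\ell$ and replace $f$ by $F$, using \eqref{fZ}, \eqref{c3} and \eqref{negl}.

For the sign, write $2\ell\theta_\kappa=|j|^2/n-j\cdot\nabla(c-\bar c)$, and let $\phi\in C_c^\infty(\Omega\times(0,T))$. Moving one factor $\phi$ inside the convolution in \eqref{delay} costs $O(\delta\ell)$, so
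\[
-\iint\phi^2j\cdot\nabla(c-\bar c)=-\eps\iint(\phi j)(t)\cdot\int_0^\infty\nabla^2\mathcal L_s*(\phi j)(t-\eps s)\,ds+o(1).
\]
The main term is nonnegative by Plancherel's theorem in $(x,t)$ and Lemma \ref{kernels}(d).
\end{proof}

\section{Passage to the limit}\label{s4}

\subsection{Compactness and the limit equation}

The friction term cancels in the balance for $\nu_\kappa:=n(1+\lambda_\kappa f)$:
\begin{equation}\label{nuk}
\frac d{dt}\la\nu_\kappa,\varphi\ra\simeq Q_\kappa[\varphi]+\lambda_\kappa\la\theta_\kappa,\varphi\ra .
\end{equation}

\begin{lemma}\label{compact}
Along a subsequence, $n(t)\rightharpoonup\mu(t)$ locally uniformly in $t\ge0$, and $\mu$ is weakly continuous.
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli argument, it suffices to show that $n(t_\kappa)-n(t_\kappa')\rightharpoonup0$ whenever $t_\kappa,t_\kappa'\le T$ and $t_\kappa-t_\kappa'\to0$. We may pass to a subsequence along which the bounded measures $|\nu_\kappa(t_\kappa)|+\lambda_\kappa\int_0^T|\theta_\kappa|\,dt$ converge to a measure $\Theta$ on $\Omega$. The set $Z=\{x:\Theta(\{x\})\ge1\}$ is finite.

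For $x\notin Z$, choose a smooth $\phi\ge0$, equal to $1$ near $x$, with $\la\Theta,\phi\ra<1$. By \eqref{nuk}, $\la\nu_\kappa(t),\phi\ra\le1+o(1)$ between $t_\kappa$ and $t_\kappa'$. At good times \eqref{c3} then gives $\la n,\phi\ra\le2$, so $F=0$ on a fixed neighbourhood of $x$.

Let $\varphi$ be smooth and locally constant near $Z$. Then $F\nabla\varphi=0$ at the good times between $t_\kappa$ and $t_\kappa'$. By \eqref{bal}, \eqref{Qb} and \eqref{negl}, $\la n(t_\kappa)-n(t_\kappa'),\varphi\ra\to0$. Such functions $\varphi$ are dense in $C(\Omega)$.
\end{proof}

The set $S=\{(x,t):\mu(t)(\{x\})\ge8\pi\}$ is closed, and its time slices $S_t$ are finite. On compact sets disjoint from $S$ we have $F=0$ for small $\kappa$.

We pass to a further subsequence so that $nf\rightharpoonup\alpha$ and $Q_\kappa\rightharpoonup Q^*$ weakly-$*$ in $L^\infty$ in time, and $\theta_\kappa\rightharpoonup\theta$ as measures. By \eqref{c3}, $\alpha$ is also the limit of $nF$. So $0\le\alpha\le C\mu$, and $\alpha$ is supported in $S$. By \eqref{bal}, the measure $\theta\ge0$ is supported in $S$ too.

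By \eqref{nuk}, $\mu+\lambda\alpha$ has a weakly right-continuous representative $\nu$. It satisfies $\mu(t)\le\nu(t)\le C\mu(t)$, and $\nu(t)=\mu(t)$ off $S_t$. For $0<s<t$,
\begin{align}
\la\nu(t)-\nu(s),\varphi\ra&=\int_s^tQ^*[\varphi]+\lambda\int_{\Omega\times(s,t]}\varphi\,d\theta,\label{nu}\\
\la\mu(t)-\mu(s),\varphi\ra&=\int_s^tQ^*[\varphi]\qquad\text{if }(\supp\nabla\varphi\times[s,t])\cap S=\emptyset.\label{mu}
\end{align}
The bound \eqref{Qb} holds for $Q^*$, with $\mu$ in place of $n$.

For a measure $\mu$ with non-atomic part $\mu^c$, define
\[
Q(\mu)[\varphi]=\la\mu^c,\Delta\varphi\ra+\frac12\iint_{x\ne y}(\nabla\varphi(x)-\nabla\varphi(y))\cdot\nabla G(x-y)\,d\mu\,d\mu .
\]
For $\varphi_{R,X}=\frac12|x-X|^2\zeta_{R,X}$, the computation that gave \eqref{poh} now gives
\begin{equation}\label{virmu}
Q(\mu)[\varphi_{R,X}]=-2a\big(\mu(B_R(X))\big)+2\sum_{x\in B_R(X)}a\big(\mu(\{x\})\big)+O\big(R+\cT_\mu(X,R)\big).
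\end{equation}

\begin{lemma}\label{defect}
For almost every $t$, all atoms of $\mu(t)$ have mass at least $8\pi$, and
\[
\alpha(t)=\sum_xa\big(\mu(t)(\{x\})\big)\dirac_x,\qquad Q^*(t)=Q(\mu(t)).
\]
\end{lemma}

\begin{proof}
As in \cite{P,DS}, take a weak-$*$ limit of the matrix measures
\[
\frac1{4\pi}(1-\Lambda(x-y))\,\zeta_{r_*,y}(x)\;e\otimes e\;n(x)n(y),\qquad e=\frac{x-y}{|x-y|},
\]
and let $\mathsf N(t)\ge0$ be its restriction to the diagonal. Split the double integral in $Q_\kappa$ at distance $R$, and let $\kappa\to0$ and then $R\to0$. With \eqref{c3} this gives, for almost every $t$,
\begin{gather}
Q^*[\varphi]=Q(\mu)[\varphi]+\sum_x\mu(\{x\})\Delta\varphi(x)-\int\nabla^2\varphi:d\mathsf N,\label{Qs}\\
\tr\mathsf N=\frac1{4\pi}\sum_x\mu(\{x\})^2\dirac_x-2\alpha .\label{trN}
\end{gather}
In particular $\mathsf N$ is purely atomic.

Almost every $t_0$ satisfies, in addition, the following: it is a Lebesgue point of $Q^*[\varphi]$ for all $\varphi\in C^2$, and $\theta(\Omega\times[t_0-h,t_0+h])=O(h)$. Fix such a $t_0$, a point $x_0$ and a unit vector $v$. Put $q_R=\frac12((x-x_0)\cdot v)^2\zeta_{R,x_0}$ and $r=L\sqrt h$, with $L$ large.

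Testing \eqref{nu} with $\zeta_{2R,x_0}-\zeta_{r/2,x_0}$ shows that, for $|t-t_0|\le h$,
\[
|Q^*(t)[q_R-q_r]|\le C\nu(t)\big(\bar B_{2R}(x_0)\setminus B_r(x_0)\big)\le C\nu(t_0)\big(B_{4R}(x_0)\setminus\{x_0\}\big)+CL^{-2}+Ch .
\]
On the other hand, $q_r\ge0$ and $\la\nu(t_0),q_r\ra=o(h)$. So \eqref{nu} gives $\int_{t_0}^{t_0\pm h}Q^*[q_r]\,dt\ge-o(h)$ for both signs. Divide by $h$, and let $h\to0$, $L\to\infty$ and $R\to0$ in turn. We find that $Q^*(t_0)[q_R]\to0$ as $R\to0$.

By \eqref{Qs}, this means that $\mathsf N(\{x_0\})=m\,{\rm Id}$, where $m=\mu(t_0)(\{x_0\})$. Hence $Q^*=Q(\mu)$, and \eqref{trN} gives $\alpha(\{x_0\})=a(m)$. Since $\alpha\ge0$, either $m=0$ or $m\ge8\pi$.
\end{proof}

\begin{lemma}\label{offS}
For every $t$, $\mu(t)$ is the sum of its atoms in $S_t$ and a density $\rho(t)$. Off $S$, $n\to\rho$ locally uniformly. For $t>0$, the function $\rho$ is a classical solution of $\partial_t\rho=\Delta\rho-\nabla\cdot(\rho\nabla G*\mu)$ off $S$. The signals converge as stated in Theorem \ref{main}.
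\end{lemma}

\begin{proof}
Suppose that $m=\mu(t_0)(\{x_0\})\in(0,8\pi)$; then $t_0>0$. Given a small $\eta$, choose $R$ such that $\mu(t)(B_R(x_0))\le m+\eta<8\pi$ for $t$ near $t_0$. Let $r=L\sqrt h$. By \eqref{mu}, $\mu(t)(B_r(x_0))\ge m-CL^{-2}$ on $[t_0-h,t_0]$. For $\eta$ small, $L$ large and then $h$ small, \eqref{virmu} and Lemma \ref{defect} give $Q^*[\varphi_{r,x_0}]\ge-a(m)>0$ almost everywhere in this interval. Hence
\[
0\le\la\mu(t_0-h),\varphi_{r,x_0}\ra\le o(h)+a(m)h<0,
\]
which is absurd. So there are no atoms off $S$.

Lemma \ref{epsreg} now bounds $n$ and $\nabla c$ locally off $S$, and \eqref{L1} gives locally uniform convergence. For $t>0$ and each $s$, we have $n(t-\eps s)\rightharpoonup\mu(t)$. So \eqref{rep} gives $c(t)\to G*\mu(t)$ in $W^{1,p}$ for $p<2$, and Duhamel's formula for $w$ gives $w(t)\rightharpoonup\mu(t)$. Thus $\rho$ is a locally H\"older continuous weak solution off $S$. Interior Schauder estimates in the space variable make it classical.
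\end{proof}

\subsection{Persistence of the aggregates}

\begin{lemma}\label{persist}
Let $(x_0,t_0)\in S$. There are a ball $B$ around $x_0$ and $h>0$ such that, for $t\in[t_0,t_0+h]$, $S_t\cap B$ is a single point $x(t)$. It depends continuously on $t$, and $\nu(t)(\{x(t)\})\ge\nu(t_0)(\{x_0\})$.
\end{lemma}

\begin{proof}
Let $\nu_0=\nu(t_0)(\{x_0\})\ge8\pi$, and let $\eta$ be a small constant. Choose $R_0$ and then $h$ so that, with $B=B_{4R_0}(x_0)$,
\[
\nu(t)(B)\le\nu_0+\eta,\qquad\nu(t)(B_{R_0}(x_0))\ge\nu_0-\eta\qquad\text{for }t\in[t_0,t_0+2h].
\]
Let $\chi(y)=(1-|y|^2)_+^2$ and $\chi_{R,X}=\chi((\cdot-X)/R)$. Since $\mu^c$ has a density, \eqref{nu} extends by mollification to these $C^{1,1}$ functions, with $Q^*=Q(\mu)$.

We claim the following for $R$ small. Let $X\in\bar B_{2R_0}(x_0)$ and $\Phi:=\la\nu(t),\chi_{R,X}\ra\ge\nu_0-2\eta$, and put $p=R\,|\la\nu(t),\nabla\chi_{R,X}\ra|$. Then
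\begin{equation}\label{claim}
R^2Q(\mu(t))[\chi_{R,X}]\ge-C(8\pi-\Phi)_+-Cp-C_0e^{-1/(C_0R^2)},
\end{equation}
where only $C_0$ depends on $R_0$.

To prove this, restrict the measures to $B$ and use the variable $y=(x-X)/R$. Then $\int(1-\chi)\,d\nu\le3\eta$. The left side of \eqref{claim} equals $Q_0+Q_1$, where
\begin{gather*}
Q_0=\la\mu^c,\Delta\chi\ra+\iint_{y\ne y'}k\,d\mu\,d\mu,\qquad
k(y,y')=-\frac{(\nabla\chi(y)-\nabla\chi(y'))\cdot(y-y')}{4\pi|y-y'|^2},\\
Q_1=R\int\nabla\chi(y)\cdot b(X+Ry)\,d\mu .
\end{gather*}
The field $b$ collects the regular part of $\nabla G$ and the mass outside $B$. It is bounded and log-Lipschitz, with constant $C_0$. The kernel $k$ is bounded, and it vanishes when both points lie outside the unit ball $B_1$. On $B_1$ we have $\Delta\chi=16|y|^2-8$, and on $B_1\times B_1$
\begin{equation}\label{kk}
\pi k=1-\frac{|y|^2+|y'|^2}2-\frac{((y+y')\cdot(y-y'))^2}{2|y-y'|^2}\ge1-|y|^2-|y'|^2-y\cdot y' .
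\end{equation}

\step{Case 1: $B$ contains an atom} All atoms lie in $|y|\le C\sqrt\eta$, where $\Delta\chi<0$. Let $m\dirac_z$ be one of them, and let $\sigma=\mu-m\dirac_z$. The definition of $p$ and $\nu\le C\mu$ give $|z|\le C(p+\sigma(B_1))$. Also
\[
Q_0\ge\int\big(\Delta\chi(y)+2mk(z,y)\big)\,d\sigma(y)+\iint_{y\ne y'}k\,d\sigma\,d\sigma .
\]
We have $k(z,y)=\pi^{-1}(1-|y|^2)_++O(|z|)$ and $m\ge8\pi$. So the first integrand is at least $8\cdot\mathbf 1_{B_1}-C|z|$. The double integral is at least $-C\eta\,\sigma(B_1)$, since $k\ge0$ on $B_{1/2}\times B_{1/2}$ and the mass outside $B_{1/2}$ is at most $C\eta$. Therefore $Q_0\ge4\sigma(B_1)-Cp$. Since $|Q_1|\le C_0R(p+\sigma(B_1))$, \eqref{claim} follows.

\step{Case 2: $B$ contains no atom} Then $\nu=\mu$. Put $m=\mu(B_1)$, $I=\int_{B_1}|y|^2d\mu$ and $v=\int_{B_1}y\,d\mu$. We have $I\le m-\Phi\le3\eta$ and $|v|\le I+p$. By \eqref{kk}, the terms of $Q_0$ that involve only $B_1$ add up to at least
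\[
\frac{(m-8\pi)(m-2I)-|v|^2}{\pi}\ge5I-C(8\pi-\Phi)_+-Cp .
\]
For $|y|<1\le|y'|$ we have $k(y,y')=\nabla\chi(y)\cdot y'/(4\pi|y'|^2)+O(|y|^2)$. So the mixed terms are at least $-C\eta(I+p)$. Subtracting $b(X)$ in $Q_1$ gives
\[
|Q_1|\le C_0Rp+C_0R^2\int_{B_1}|y|^2\log\frac e{R|y|}\,d\mu\le p+I+C_0'e^{-1/(C_0'R^2)}.
\]
For the last step, distinguish whether $C_0R^2\log(e/(R|y|))$ exceeds $1$ or not. This proves \eqref{claim}.

\step{Conclusion} Let $\Phi_R(t)$ be the maximum of $\la\nu(t),\chi_{R,X}\ra$ over $X\in\bar B_{2R_0}(x_0)$, and let $u=(\nu_0-\Phi_R)_+$. Then $u(t_0)=0$ and $u$ is right-continuous. It has no upward jumps, because $\theta\ge0$.

If $u(t)<\eta$, any maximiser $X$ lies within $R$ of $B_{R_0}(x_0)$. So it is an interior point, and $p=0$ there. Keep this $X$ fixed and use \eqref{nu}, \eqref{claim} and right-continuity. The upper right Dini derivative of $u$ then satisfies
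\[
R^2D^+u\le Cu+C_0e^{-1/(C_0R^2)} .
\]
If $h$ is small in terms of $C_0$, Gr\"onwall's inequality gives $u\to0$ on $[t_0,t_0+h]$ as $R\to0$. Hence $\nu(t)$ has an atom of mass at least $\nu_0$, which must lie in $B_{R_0}(x_0)$. It belongs to $S_t$, since $\nu\le C\mu$. The rest of $B$ has mass at most $\eta$, so there is no other atom. Continuity follows because $S$ is closed.
\end{proof}

\begin{lemma}\label{finite}
For all $t>0$ we have $\nu(t)=\mu(t)+\lambda\sum_{x\in S_t}a(\mu(t)(\{x\}))\dirac_x$. For each $\eta\in(0,1)$ there are finitely many times $T_k$ such that, on every $[T_k,T_{k+1})$, $S$ is a union of disjoint continuous curves. The masses on these curves are nondecreasing and right-continuous, with jumps smaller than $\eta$.
\end{lemma}

\begin{proof}
On the curve of Lemma \ref{persist}, let $m(t)$ and $\hat m(t)$ be the masses of $\mu$ and $\nu$. For every small ball $B'$ around $x_0$,
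\[
\limsup_{t\downarrow t_0}\rho(t)(B')\le\limsup_{t\downarrow t_0}\big(\nu(t)(B')-\hat m(t)\big)\le\nu(t_0)(\bar B'\setminus\{x_0\}).
\]
So $m$ and $\hat m$ are right-continuous at $t_0$. By Lemma \ref{defect}, $\hat m=m+\lambda a(m)$ at every point of $S$. It follows that $m(t)\ge m(t_0)$.

A continuous curve in $S$ has a limit at its endpoint, since the slices of $S$ are finite. Also, $\mu(t)(\{x\})$ is upper semicontinuous in $(x,t)$. Hence each point of $S$ starts a unique forward curve, defined for all later times, with nondecreasing mass. When curves meet, weak continuity shows that the new mass is at least the sum of the old ones.

The total atomic mass $A(t)$ is therefore nondecreasing, right-continuous and at most $M$. If the forward map $S_s\to S_t$ is not onto, then $A(t)\ge A(s)+8\pi$. Only finitely many jumps of $A$ have size at least $\eta$. Between them the forward maps are onto, so $\#S_t$ is nonincreasing and right-continuous. We take as the $T_k$ the times of these jumps of $A$ and the jump times of $\#S_t$.
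\end{proof}

\section{Point dynamics and uniqueness}\label{s5}

\subsection{Regularity near an aggregate}

In this section $c=G*\mu$. We first record an identity. Suppose that $\rho$ is continuous and solves the first equation of \eqref{PD} off $C^1$ curves $x_i$. Then, in distributions,
\begin{equation}\label{sink}
\partial_t\rho=\Delta\rho-\nabla\cdot(\rho\nabla c)-\sum_im_i\,\rho(x_i,t)\dirac_{x_i}.
\end{equation}
To see this, multiply a test function by $1-\zeta_{R,x_i(t)}$ and let $R\to0$. Use that $\int\Delta\zeta=0$ and $-\int\nabla\zeta\cdot y/(2\pi|y|^2)\,dy=1$. Moreover, if $\rho\in L^3$ near $\supp\varphi$, then
\begin{equation}\label{unsym}
Q(\mu)[\varphi]=\int\rho\,(\Delta\varphi+\nabla c\cdot\nabla\varphi)+\sum_im_i\nabla c_i(x_i)\cdot\nabla\varphi(x_i).
\end{equation}

The next lemma applies both to the limit of Section \ref{s4} and to an arbitrary $\lambda$-continuation. On each interval $[T_k,T_{k+1})$, both have the following two properties.

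\begin{itemize}
\item[(W)] With $\nu=\mu+\lambda\sum_ia(m_i)\dirac_{x_i}$,
\[
\la\nu(t)-\nu(s),\varphi\ra=\int_s^tQ(\mu)[\varphi]+\lambda\sum_i\int_{(s,t]}\varphi(x_i)\,d\,a(m_i).
\]
\item[(E)] If a closed cylinder of radius $R$ lies in $\{T_k<t<T_{k+1}\}$, and all its time slices have mass at most $\eta\le\eta_1/2$, then $\rho\le C\eta R^{-2}$ at its top centre.
\end{itemize}
For the limit, subtract \eqref{mu} from \eqref{nu} with $\varphi$ constant near the curves. This identifies $\lambda\theta$ and gives (W), while (E) follows from Lemma \ref{epsreg}. For a $\lambda$-continuation, (W) follows from \eqref{PD}, \eqref{sink} and \eqref{unsym}, because the mobility equals $m/(m+\lambda a(m))$. The proof of Lemma \ref{epsreg}, with $c=G*\mu$, gives (E).

\begin{lemma}\label{reg}
There are $\eta_3,\gamma\in(0,1)$ with the following property. Let $\eta\le\eta_3$, $B=B_{4R_0}(x_0)$ and $h\le h_0(R_0,\eta)$. Suppose that on $[t_0,t_0+h]\subset[T_k,T_{k+1})$ the ball $B$ contains a single atom $m(t)\dirac_{x(t)}$, with $x(t)\in B_{R_0}(x_0)$, and that
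\[
\rho(t)(B)\le\eta,\qquad m(t_0+h)-m(t_0)\le\eta .
\]
Then, for $t>t_0$, the functions $x$ and $m$ are $C^1$, $\rho$ is continuous across the curve, and \eqref{PD} holds in $B$. On $B_{2R_0}(x_0)$,
\begin{equation}\label{scale}
\|\rho(t)\|_\infty+(t-t_0)^{\gamma/2}[\rho(t)]_{C^\gamma}\le\frac{C\eta}{t-t_0},
\end{equation}
with $C$ independent of $\eta$ and $R_0$.
\end{lemma}

\begin{proof}
Let $t_0=0$, $d=|x-x(t)|$, $\hat m=m+\lambda a(m)$ and $c_*=c-mG(\cdot-x(t))$. The mass outside $B$ contributes terms bounded by a constant $C_0(R_0)$. We choose $h$ so that $C_0\sqrt h\le\eta$.

\step{Step 1. The curve is almost at rest on the parabolic scale} For $s<t$, let $R=\sqrt{t-s}$. Test (W) with the components of $\varphi=(x-x(s))\zeta_{R,x(s)}$. Every pair in $B\times B$ that contributes to $Q$ involves $\rho$, so $|Q[\varphi]|\le C\eta/R+C_0$. The density terms on the left of (W), and the last term of (W), are $O(\eta R)$. As long as the curve stays in $B_R(x(s))$, it therefore moves by at most $C\eta R$. By continuity it does stay there, and
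\begin{equation}\label{hol}
|x(t)-x(s)|\le C\eta\sqrt{t-s}.
\end{equation}
Now (E) gives $\rho\le C\eta\min\{d,\sqrt t\}^{-2}$ on $B_{3R_0}(x_0)$. Consequently,
\[
\Big|\nabla c+\frac m{2\pi}\frac{x-x(t)}{d^2}\Big|\le\frac{C\eta}d\qquad\text{for }d\le\sqrt t .
\]

\step{Step 2. A first barrier} Off the curve, $\cP\rho=0$, where $\cP=\partial_t-\Delta+\nabla c\cdot\nabla-\rho+c$. Let $\psi_\beta\approx d^{-\beta}$ be given by Lemma \ref{dist}. As $m\ge8\pi$ and $c\ge0$, for $\beta\in\{\frac12,3\}$ and $d\le\sqrt t$,
\[
\cP\psi_\beta\ge\big(\beta(4-\beta)-C\eta\big)d^{-\beta-2}\ge d^{-\beta-2}.
\]
So $W=A\eta\,t^{-3/4}\psi_{1/2}+A'\psi_3$ is a positive strict supersolution in $\{0<d\le\sqrt t/2\}$, for all $A,A'>0$. If $A$ is a large constant, then $\rho\le W$ on $\{d=\sqrt t/2\}$. Also $\rho/W\to0$ uniformly as $d\to0$. By the maximum principle for $\rho/W$, we get $\rho\le W$. Letting $A'\to0$,
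\begin{equation}\label{half}
\rho\le C\eta\,t^{-3/4}d^{-1/2},\qquad|\nabla c_*|\le C\eta\,t^{-1/2}\qquad\text{for }d\le\sqrt t/2 .
\end{equation}

\step{Step 3. The law of motion} By \eqref{half}, $\rho$ is bounded in $L^3$ near the curve, locally in $t>0$. So $m$ and $\nabla c_*(x(t),t)$ are continuous. We repeat Step 1 for $s>0$, with constants that now depend on a lower bound for $s$. We have $\la\rho,\varphi\ra=O(R^{5/2})$. By \eqref{unsym}, $Q[\varphi]=m\nabla c_*(x(\cdot))+O(R^{1/2})$. Testing (W) with $\zeta_{R,x(s)}$ gives $m(t)-m(s)=O(R^{3/2})$. Therefore
\[
\hat m(t)\big(x(t)-x(s)\big)=\int_s^tm\,\nabla c_*(x(\cdot))+O\big((t-s)^{5/4}\big).
\]
Hence $x\in C^1$, the third equation of \eqref{PD} holds, and $|\dot x|\le C\eta\,t^{-1/2}$.

\step{Step 4. Continuity of the density} For $L^2\le h$, put $v(y,s)=\eta^{-1}L^2\rho(x(L^2s)+Ly,L^2s)$, where $\frac12\le s\le1$ and $0<|y|\le\frac14$. Then $0\le v\le C|y|^{-1/2}$ and $|\cP_0v|\le C/|y|$, where
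\[
\cP_0=\partial_s-\Delta-\frac m{2\pi}\frac y{|y|^2}\cdot\nabla+b\cdot\nabla,\qquad|b|\le1 .
\]
Direct computation gives
\[
\cP_0|y|^{-1}>0,\qquad\cP_0|y|\le-4/|y|,\qquad\cP_0(|y|^2+s)<0 .
\]
By the first inequality, the comparison principle holds in punctured cylinders for functions that are $o(1/|y|)$. Comparing $(s-\frac12)v$ with $C(1-|y|)$ shows that $v\le C$ for $s\ge\frac58$.

Let $\mathsf o(r)$ be the oscillation of $v$ on $\{0<|y|\le r\}\times[s_*-r^2,s_*]$, where $s_*\ge\frac34$ and $r\le\frac14$. Choose a point with $|y|=r/2$ and $s=s_*-3r^2/4$. One of the nonnegative functions $\sup v-v$ and $v-\inf v$, call it $V$, is at least $\mathsf o(r)/2$ there. Harnack's inequality in the annulus $r/4<|y|<r$ gives a constant $\vartheta>0$ such that
\[
V\ge\vartheta\,\mathsf o(r)-Cr\quad\text{on }\{|y|=r/2\}\times[s_*-r^2/2,s_*].
\]
Inside this cylinder, comparison gives
\[
V\ge\vartheta\,\mathsf o(r)\Big(\frac{|y|^2+s-s_*}{r^2}+\frac14\Big)-C(r-|y|).
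\]
Thus $\mathsf o(r/4)\le(1-3\vartheta/16)\,\mathsf o(r)+Cr$, and so $\mathsf o(r)\le Cr^\gamma$ for some $\gamma>0$. Together with interior estimates off the curve, this proves continuity and \eqref{scale}.

\step{Step 5. The law for the mass} Take $\varphi$ supported in $B$ and equal to $1$ near the curve. Comparing (W) with \eqref{sink} gives $\dot m=m\,\rho(x(t),t)$.
\end{proof}

\subsection{Uniqueness through the singular times}

\begin{proposition}\label{unique}
Two $\lambda$-continuations $\mu$ and $\tilde\mu$ of $n_0$ coincide.
\end{proposition}

\begin{proof}
By weak continuity, it suffices to show that if they agree at some time, then they agree shortly afterwards. Shift that time to $0$. On a short interval $[0,h]$, the atoms $(x_i,m_i)$ and $(\tilde x_i,\tilde m_i)$ start from the same values. The densities converge to their common initial value in $L^1$ as $s\downarrow0$, since they converge pointwise off the atoms and their masses converge. Below, $C$ may depend on $\mu(0)$, but not on $\eta$ or $h$.

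\step{Step 1. Scale-invariant smallness} We apply Lemma \ref{reg} near the atoms, and \eqref{L1} away from them, where the densities are bounded. This shows that $s\|\rho(s)\|_\infty+s^{1+\gamma/2}[\rho(s)]_{C^\gamma}\to0$ as $s\downarrow0$. We also have
\[
\sup_x\int\frac{\rho(y)\,dy}{|x-y|}\le C\|\rho\|_\infty^{1/2},\qquad
\|\nabla^2G*\rho\|_\infty\le C\big(R^\gamma[\rho]_{C^\gamma}+\|\rho\|_\infty+R^{-2}\big)\quad(R\le r_*).
\]
Take for $R$ a large multiple of $\sqrt s$. Then, for any $\eta>0$, we can choose $h\le\eta^2$ so that both solutions satisfy on $(0,h]$
\begin{equation}\label{sm}
\|\rho\|_\infty+s^{\gamma/2}[\rho]_{C^\gamma}+\|\nabla^2G*\rho\|_\infty+\dot m_i\le\frac\eta s,\qquad
\sup_x\int\frac{\rho(y)\,dy}{|x-y|}+|\dot x_i|\le\frac\eta{\sqrt s}.
\end{equation}
Put $v=\rho-\tilde\rho$, $z_i=x_i-\tilde x_i$ and $d=\min_i|x-x_i(s)|$, with $d=\infty$ if there are no atoms. The quantity
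\[
\cN=\sup_{0<s\le h}\Big(\|v(s)\|_1+\sum_i|m_i-\tilde m_i|(s)+\sum_i\frac{|z_i(s)|}{\sqrt s}\Big)
\]
is finite. We show that it vanishes.

\step{Step 2. The adjoint problem} Let $b=\sum_im_i\nabla G(\cdot-x_i)$ and $\cP^*=-\partial_s-\Delta-b\cdot\nabla$. Fix $t\le h$, and let $g_0(x)$ and $g_1(x,s)$ be smooth and supported away from the curves $x_i$. We claim that the problem
\[
\cP^*\varphi=g_1/d\ \text{ off the curves},\qquad\varphi(t)=g_0,
\]
has a solution for $0<s<t$ that vanishes on the curves and satisfies
\begin{equation}\label{grad}
\|\nabla\varphi(s)\|_\infty\le C\big((t-s)^{-1/2}\|g_0\|_\infty+\|g_1\|_\infty\big).
\end{equation}
Indeed, near each curve let $\psi=\psi_{-1}\approx d$ be given by Lemma \ref{dist}. Since $m_i\ge8\pi$, we have $\cP^*\psi\ge2/d$ for $d\le2\sqrt h$. Define
\[
W_0=\min\{2\psi/\sqrt{t-s},\,1\},\qquad W_1=3\min\{\psi,\,\sqrt{t-s}\},
\]
using the second entries far from the curves. Checking each entry where it is the smaller one, we find $\cP^*W_0\ge0$ and $\cP^*W_1\ge1/d$ in the viscosity sense. Solve the Dirichlet problems outside thin tubes around the curves, and shrink the tubes. This gives a solution with $|\varphi|\le\|g_0\|_\infty W_0+\|g_1\|_\infty W_1$. The interior gradient estimate on cylinders of radius $\frac14\min\{d,\sqrt{t-s}\}$ gives \eqref{grad}.

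\step{Step 3. Duality} Subtract the two equations \eqref{sink}, and test with $\varphi$ cut off at distance $r$ from the curves $x_i$. The errors from the cut-off tend to zero with $r$, because $v$ is bounded for positive times and $|\varphi|\le d\,\|\nabla\varphi\|_\infty$. As $\|v(s)\|_1\to0$ for $s\downarrow0$, we obtain
\begin{equation}\label{dual}
\int v(t)g_0+\int_0^t\!\int\frac{vg_1}d=\int_0^t\Big(\int\mathcal F\cdot\nabla\varphi+\sum_i\dot{\tilde m}_i\,\varphi(\tilde x_i)\Big)ds .
\end{equation}
Here, with $\mathcal G_i=G(\cdot-x_i)-G(\cdot-\tilde x_i)$,
\[
\mathcal F=v\,\nabla G*\rho+\tilde\rho\,\nabla G*v+\tilde\rho\sum_i\big((m_i-\tilde m_i)\nabla G(\cdot-x_i)+\tilde m_i\nabla\mathcal G_i\big).
\]
We claim that the integrand on the right of \eqref{dual} is at most $C\eta s^{-1/2}\cN\|\nabla\varphi\|_\infty$ in absolute value. By \eqref{sm} and $\varphi(x_i)=0$, this is immediate for all terms except those with $\nabla\mathcal G_i$.

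For these, let $\phi=\zeta_{\sqrt s,x_i}$, and note that $|z_i|\le4\eta\sqrt s$. We have $|\nabla\mathcal G_i|\le C|z_i|/(|x-x_i||x-\tilde x_i|)$. Using the H\"older bound in \eqref{sm} on $\supp\phi$, and the last bound in \eqref{sm} outside it, we get
\[
\int|\tilde\rho-\tilde\rho(x_i)\phi|\,|\nabla\mathcal G_i|\le C\eta|z_i|/s .
\]
The remaining part is $\tilde\rho(x_i)\le\eta/s$ times
\[
\int\phi\,\nabla\varphi\cdot\nabla\mathcal G_i=\varphi(x_i)-\varphi(\tilde x_i)-\int\phi\varphi\,\mathcal G_i-\int\varphi\,\nabla\phi\cdot\nabla\mathcal G_i=O\big(|z_i|\,\|\nabla\varphi\|_\infty\big).
\]
This proves the claim. We insert \eqref{grad} into \eqref{dual} and take the supremum over $g_0$ and $g_1$ separately. The result is
\begin{equation}\label{vest}
\|v(t)\|_1\le C\eta\,\cN,\qquad\int_0^t\!\int\frac{|v|}d\le C\eta\sqrt t\,\cN .
\end{equation}

\step{Step 4. The atoms} The mobility is a Lipschitz function of the mass. So \eqref{PD} and \eqref{sm} give
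\[
|\dot z_i|\le C\int\frac{|v|}d+C\eta s^{-1/2}\cN .
\]
By \eqref{vest}, $|z_i(t)|\le C\eta\sqrt t\,\cN$. Next, test both equations (W) with a fixed cut-off equal to $1$ near $x_i(0)$ and $0$ near the other atoms. On the support of its gradient, the densities and the fields $\nabla c$, $\nabla\tilde c$ are bounded. Hence $|m_i-\tilde m_i|(t)\le\|v(t)\|_1+Ch\,\cN$.

Altogether $\cN\le C\eta\,\cN$, and so $\cN=0$ for small $\eta$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mu$ be a subsequential limit from Section \ref{s4}, and apply Lemma \ref{finite} with $\eta=\eta_3/4$. Let $t_1\in(T_k,T_{k+1})$ and $x_0\in S_{t_1}$. The mass of this atom jumps by less than $\eta_3/4$ at $t_1$. By weak continuity, the hypotheses of Lemma \ref{reg} hold with $\eta=\eta_3$ in a small ball around $x_0$, on a short interval with $t_1$ in its interior. With Lemma \ref{offS}, this shows that $\mu$ is a $\lambda$-continuation.

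Proposition \ref{unique} completes the proof of part a). It also shows that all subsequential limits agree, so the convergences in Lemmas \ref{compact} and \ref{offS} hold for the whole family.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Suppose that $\mu^\lambda=\mu^{\lambda'}=\mu$ with $\lambda\ne\lambda'$. By \eqref{PD}, $\dot x_i=0$ whenever $m_i>8\pi$. Such an atom therefore stays at its position forever, with nondecreasing mass. Also $a(m_i)\dot x_i=0$ for every atom, so (W) reduces to $\frac d{dt}\la\mu,\varphi\ra=Q(\mu)[\varphi]$.

Let $\eta$ be small and $R\le\eta r_*$. Suppose that $n_0$ has mass $m'\in[10\pi,20\pi]$ in $B_{\eta^3R}(X)$, and no further mass in $B_{R/\eta}(X)$. We claim that at some time there is an atom of mass larger than $m'-\pi$ in $B_R(X)$. Testing with $\zeta_{R/2,X}$ and $\zeta_{R/(2\eta),X}$ gives, for $t\le\eta^2R^2$,
\[
\mu(t)(B_R(X))=m'+O(\eta^2),\qquad\cT_{\mu(t)}(X,R)\le C\eta .
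\]
If the claim were false, \eqref{virmu} would give $Q[\varphi_{R,X}]\le-2$ for these times. Then
\[
\la\mu(\eta^2R^2),\varphi_{R,X}\ra\le10\pi\eta^6R^2-2\eta^2R^2<0,
\]
which is impossible.

Now let $R=\eta r_*$ and $R'=\eta^5R$, and take two points $X_\pm$ at distance $\eta^3R$. Let $n_0$ consist of two smooth bumps of mass $10\pi$, supported in $B_{\eta^3R'}(X_\pm)$. The claim, applied to each bump with radius $R'$, gives two atoms of mass larger than $9\pi$ at different points. Applied to both bumps together with radius $R$, it gives an atom of mass larger than $19\pi$. All of these persist and never move, which contradicts $M=20\pi$.

So the continuations are pairwise different. The second statement follows from Theorem \ref{main}.
\end{proof}

\appendix
\section{Appendix}\label{app}

\subsection*{Heat kernel estimates}

\begin{lemma}\label{kernels}
Let $\tau\le1/2$, $k\in\{1,2,3\}$ and $\omega(s)=e^{-s}(1+s^{-1/2})$.
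\begin{itemize}
\item[(a)] We have $0\le\mathcal K_s\le C(s+\ell)$, $\|\mathcal K_s\|_1=s$, and
\[
|\nabla^k\mathcal K_s|\le\frac C{(|z|+\delta\sqrt s)^k},\qquad
|\nabla^k\mathcal L_s|\le\frac{C\omega(s)}{(|z|+\delta)^k},\qquad
|\nabla^kH|\le\frac C{(|z|+\delta)^k}.
\]
\item[(b)] We have $\Lambda\le2e^{-|z|/(2\delta)}$, $G_\tau=\frac1{2\pi}\log\frac1{|z|+\delta}+O(1)$ and $|\nabla G_\tau|\le C/(|z|+\delta)$. On $B_{4r_*}$, $\nabla G_\tau=\nabla K+O(1)$. Away from $0$, $G_\tau\to G$ in $C^1$.
\item[(c)] The kernel $H$ is even. On $B_{r_*}$, its Hessian differs by $O(1)$ from that of a radial function, and $\eps\Delta H=-\lambda_\kappa\Lambda/(4\pi)+O(\eps\ell)$.
\item[(d)] For all Fourier modes $\xi$ and all real $\varsigma$, $\operatorname{Re}\int_0^\infty e^{-i\varsigma s}\widehat{\mathcal L}_s(\xi)\,ds>0$.
\end{itemize}
\end{lemma}

\begin{proof}
The Gaussian bounds give $P_r\le C(1+1/r)$ and $\int_s^\infty|\nabla^kP_r|\,dr\le C(|z|+\sqrt s)^{-k}$. These imply (a), and the bound for $\nabla G_\tau=\nabla\mathcal L_0$.

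Put $p=1+|\xi|^2$ and $q=1+\tau|\xi|^2$. The symbols of $G_\tau$ and $-\Delta H$ are
\[
\frac1{pq}=\frac1{1-\tau}\Big(\frac1p-\frac\tau q\Big),\qquad
(p-1)\Big(\frac1{p^2q}+\frac1{pq^2}\Big)=\frac1{q^2}+\widehat G_\tau-\widehat H .
\]
In the plane, the kernel of $\tau/q$ is $\int_0^\infty e^{-s-|z|^2/(4\tau s)}(4\pi s)^{-1}ds$, whose gradient is $-z\Lambda/(2\pi|z|^2)$. The kernel of $q^{-2}$ is $\Lambda/(4\pi\tau)$. Periodisation changes these two kernels by exponentially small terms, and $0\le G_\tau,H\le C\ell$. Replacing $P_r$ by the planar Gaussian changes $\nabla^2H$ by $O(1)$ on $B_{r_*}$. This gives (b) and (c).

With $u=i\varsigma$, the integral in (d) equals
\[
\frac1u\Big(\frac1{pq}-\frac1{(u+p)(u+q)}\Big)=\frac{u+p+q}{pq\,(u+p)(u+q)} .
\]
Its real part is $(p+q)/|(u+p)(u+q)|^2$.
\end{proof}

\subsection*{An inequality for almost stationary densities}

The next lemma is a quantitative form of the symmetrisation argument in \cite{CHVY}.

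\begin{lemma}\label{steiner}
Let $N\in C_c^1(\mathbb R^2)$ be nonnegative, with mass $m>0$. Let $\nabla K(z)=-z\,\varkappa(|z|)$ be bounded, with $\varkappa\ge\varkappa_0>0$ up to the diameter of $\supp N$. Put $g=\nabla N-N\,\nabla K*N$. If $\mathcal R$ is the reflection in a line through the centre of mass of $N$, then
\[
|\la N,\psi-\psi\circ\mathcal R\ra|\le\frac{2\|g\|_1}{\varkappa_0m}\Lip(\psi).
\]
\end{lemma}

\begin{proof}
Let the line be $\{x_1=0\}$. We integrate over the subgraph $\{(x,h):0<h<N(x)\}$ with the measure $dx\,dh$. The subgraph is a union of maximal segments $I$ parallel to the $x_1$-axis. Let $z(x,h)$ be the first coordinate of the midpoint of the segment through $(x,h)$. Then $\int z\,dx\,dh=\int x_1N=0$.

Since $N=h$ at both ends of $I$, we have $\int_I\partial_1\log N\,dx_1=0$. Hence
\[
-\int\operatorname{sign}(z)\,\partial_1K*N\,dx\,dh=\int\operatorname{sign}(z)\,\frac{g_1}N\,dx\,dh\le\|g\|_1 .
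\]
By symmetrisation, the left side is half the double integral of
\[
(\operatorname{sign}z-\operatorname{sign}z')\,(x_1-x_1')\,\varkappa(|x-x'|).
\]
Consider two segments $I,I'$ with $z\ge z'$. The density $\mathsf p$ of $x_1-x_1'$ on $I\times I'$ is symmetric about $z-z'$ and decreases away from that point. So $\mathsf p(s)\ge\mathsf p(-s)$ for $s\ge0$, and
\[
\int_I\!\int_{I'}(x_1-x_1')\varkappa=\int_0^\infty s\,\varkappa\,\big(\mathsf p(s)-\mathsf p(-s)\big)\,ds\ge\varkappa_0|I||I'|(z-z').
\]
It follows that $\varkappa_0m\int|z|\,dx\,dh\le\|g\|_1$. Finally, reflecting a segment in $\{x_1=0\}$ gives the same set as translating it by $-2z$. So the left side of the claim is at most $2\Lip(\psi)\int|z|\,dx\,dh$.
\end{proof}

\subsection*{Linear parabolic equations}

We use the following classical interior estimates \cite{LSU,Lie}. They concern a cylinder $B_R\times(t_0-R^2,t_0]$ with $R\le1$ and a drift $|b|\le A/R$, and the constants depend on $A$. If $v\ge0$ solves $\partial_tv=\Delta v-\nabla\cdot(vb)$, then on the cylinder of half the radius
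\begin{equation}\label{L1}
\|v\|_\infty+R^\gamma[v]_{C^{\gamma,\gamma/2}}\le CR^{-2}\sup_t\|v(t)\|_{L^1(B_R)} .
\end{equation}
If the cylinder is cut off at the initial time, the same holds with $C\|v(0)\|_{C^1}$ added on the right.

If $\partial_tv-\Delta v+b\cdot\nabla v=g$, then $|\nabla v|\le C(R^{-1}\|v\|_\infty+R\|g\|_\infty)$ on the half cylinder. If in addition $v\ge0$, then Harnack's inequality holds with the additive error $CR^2\|g\|_\infty$.

The barriers in Section \ref{s5} are built from the following regularised powers of the distance.

\begin{lemma}\label{dist}
Let $x(t)$ be a curve in $\mathbb R^2$, defined on an interval, with $|x(t)-x(s)|\le\eta\sqrt{|t-s|}$ for a small $\eta$. Let $d=|x-x(t)|$ and $\beta\in\{-1,\frac12,3\}$. There is a function $\psi_\beta$ of class $C^{2,1}$ in $\{d>0\}$ such that
\[
|\nabla^k(\psi_\beta-d^{-\beta})|\le C\eta\,d^{-\beta-k}\quad(k=0,1,2),\qquad|\partial_t\psi_\beta|\le C\eta\,d^{-\beta-2}.
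\]
\end{lemma}

\begin{proof}
Extend the curve by a constant to earlier times, and put $X_R(t)=R^{-2}\int_{t-R^2}^tx$. Then $|X_R-x(t)|\le\eta R$ and $|\dot X_R|\le\eta/R$. Let $\phi\ge0$ be smooth, radial, nonzero and supported in $\{\frac12<|y|<2\}$, and set
\[
\psi_\beta(x,t)=C_\beta\int_0^\infty R^{-\beta}\,\phi\Big(\frac{x-X_R(t)}R\Big)\frac{dR}R .
\]
Choose $C_\beta$ so that the integral equals $d^{-\beta}$ when $X_R(t)$ is replaced by $x(t)$. Only $d/3\le R\le3d$ contributes, and the estimates follow by differentiating under the integral.
\end{proof}

\end{document}
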